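# The Euler limit with contact discontinuities for anharmonic chains with polynomial potentials, using a temperature-weighted relative entropy

Claude

*Autonomous unpublished manuscript*

**Abstract:** We derive the full compressible Euler system, in Lagrangian coordinates, from a chain of $N$ anharmonic oscillators perturbed by a noise that leaves no trace in the limit. The potential may be any confining polynomial, such as the quartic Fermi–Pasta–Ulam–Tsingou potential. The Euler solution may contain contact discontinuities of any number and size. Earlier derivations required a potential of at most quadratic growth and a smooth solution. The noise consists of random exchanges of neighbouring momenta and a white noise whose intensity may be as small as $\exp(-N^c)$. The proof weights the relative entropy by the temperature, which removes the energy current. It rests on a local second law for the chain, valid for all macroscopic times.

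## 1. Introduction

Consider $N$ oscillators on the ring $\mathbb Z_N$, whose stretches $r_j$ and momenta $p_j$ obey
$$
dr_j=(p_j-p_{j-1})\,dt,\qquad dp_j=\big(V'(r_{j+1})-V'(r_j)\big)dt+\sqrt{2\delta}\,dB_j. \tag{1.1}
$$
The $B_j$ are independent Brownian motions. In addition, $p_{j-1}$ and $p_j$ are exchanged at the rings of independent Poisson clocks of rate $\gamma$. Write $\omega=(\omega_j)$ with $\omega_j=(r_j,p_j)$, and let $\omega^j$ be the configuration after this exchange. Put $F_j=V'(r_j)$ and $e_j=p_j^2/2+V(r_j)$. The generator is
$$
\mathcal LG=\mathcal AG+\gamma\sum_j\big[G(\omega^j)-G(\omega)\big]+\delta\sum_j\partial_{p_j}^2G,\qquad 
\mathcal A=\sum_j\big[(p_j-p_{j-1})\partial_{r_j}+(F_{j+1}-F_j)\partial_{p_j}\big].
$$

At position $x=j/N\in\mathbb T=\mathbb R/\mathbb Z$ and time $Nt$, the local averages $(\ell,u,E)$ of $(r,p,e)$ are expected to solve the Euler system
$$
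\ell_t=u_x,\qquad u_t=\tau_x,\qquad E_t=(\tau u)_x, \tag{1.2}
$$
where $\tau$ is the equilibrium tension. Besides shocks and rarefactions, (1.2) has contact discontinuities. These sit at a fixed $x$, with $u$ and $\tau$ continuous and an arbitrary jump in the temperature $\theta$.

The main tool for such limits is Yau's relative entropy method [Y]. Olla, Varadhan and Yau [OVY] used it to obtain the Euler equations from a Hamiltonian gas with weak noise. They had to modify the kinetic energy, because the method needs an exponential moment of the energy current.

For the chain, the closest result is that of Braxmeier-Even and Olla [BO], with $\delta=0$, fixed $\gamma$ and boundary forces. It has two restrictions. First, the potential grows at most quadratically. This excludes the quartic potential, for which the energy current $-p_jF_{j+1}$ has no exponential moment. Second, the solution of (1.2) is smooth. The results known to us outside this framework concern harmonic chains [BHO, KO], or isothermal models with a strong artificial viscosity [F, MO].

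Both restrictions come from one term, the energy current multiplied by $\partial_x(1/\theta)$. For the Navier–Stokes–Fourier system, Vasseur and Wang [VW], building on Serre and Vasse&#117;r [SV], avoid this term by weighting the relative entropy with the temperature of the limit. The energy then has a constant coefficient, and only the entropy feels the cut-off placed at the jump. Multidimensional continuations are in [KVW, FLV], and the same weight appears in [D, FN].

Here we carry this idea to the particle system and, for $\delta>0$, remove both restrictions. The missing ingredient is a cut-off for the entropy of an $N$-particle law. We obtain one by observing an interval of the chain through a blur that increases geometrically towards its ends.

We assume that $V\in C^2(\mathbb R)$ and that, for some $q\in(1,2]$,
$$
V\ge0,\qquad \lim_{|r|\to\infty}V(r)/|r|=\infty,\qquad |V'|^q+|V''|^q\le C(1+V). \tag{1.3}
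$$
Let $S$ denote differential entropy, $S(f)=-\int f\log f$, and let $H(\cdot|\cdot)$ denote relative entropy. For a translation-invariant law $\mu$ on $\Omega=(\mathbb R^2)^{\mathbb Z}$, the entropy per site is $\bar s(\mu)=\inf_k k^{-1}S(\omega_1,\dots,\omega_k)$.

For $\lambda=(u,\tau,\theta)\in\mathbb R^2\times(0,\infty)$, the one-site Gibbs law is
$$
\nu_\lambda(dr\,dp)=\mathcal Z(\lambda)^{-1}\exp\big(-(e-up-\tau r)/\theta\big)\,dr\,dp.
$$
It satisfies $\nu_\lambda(p)=u$ and $\nu_\lambda(V')=\tau$. Set $\ell=\nu_\lambda(r)$, $E=\nu_\lambda(e)$ and $s=S(\nu_\lambda)$, so that $dE=\theta\,ds+\tau\,d\ell+u\,du$. The pair $(\ell,s)$ is the gradient of $\theta\log\mathcal Z(0,\tau,\theta)$, whose Hessian in $(\tau,\theta)$ is positive definite. Hence $\partial_\theta s>0$, and $\tau=\mathcal T(\ell,s)$ for a smooth function $\mathcal T$. For any law $\mu$ on $\mathbb R^2$ with finite energy,
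$$
\theta\,H(\mu|\nu_\lambda)=(\mu-\nu_\lambda)(e-up-\tau r)-\theta\big(S(\mu)-s(\lambda)\big). \tag{1.4}
$$
This is the temperature-weighted relative entropy.

Fix a compact box $\mathcal K\subset\mathbb R^2\times(0,\infty)$ and a measurable initial profile $\lambda(0,\cdot):\mathbb T\to\mathcal K$. Put $s_0(x)=s(\lambda(0,x))$. A measurable map $\lambda:[0,T]\times\mathbb T\to\mathcal K$ extending this profile is a *shock-free solution* if:

- $u$ and $\tau$ are Lipschitz;
- $s(\lambda(t,x))=s_0(x)$ for all $(t,x)$;
- $\ell_t=u_x$ and $u_t=\tau_x$ in distributions.

Then $\lambda(\cdot,x)$ is Lipschitz uniformly in $x$, and the third equation of (1.2) follows from the formula for $dE$. No regularity in $x$ is required of $\theta$.

Let $\lambda_j(t)$ be the average of $\lambda(t,\cdot)$ over $[(j-1)/N,j/N]$, and let $\nu_t^N=\bigotimes_j\nu_{\lambda_j(t)}$. Denote by $f_t$ the law of $\omega(t)$. For an arc $I\subset\mathbb T$, let $I_N=\{j:j/N\in I\}$.

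**Theorem 1.1.** *Assume (1.3). Fix $\alpha\in(0,1]$, and set $\kappa=(q-1)/(3q+1)$ and $c=\alpha\kappa/12$. Suppose that $\gamma=\gamma_N$ and $\delta=\delta_N$ satisfy*
$$
N^{\alpha-1}\le\gamma\le N^{1-\alpha},\qquad \exp(-N^c)\le\delta=o(1/N),
$$
*and that $H(f_0|\nu_0^N)=o(N)$.*

*(i) Let $t\ge0$ be arbitrary and let $I$ be an arc with $0<|I|<1$. Average over $j\in I_N$ the laws of $(\omega_{j+i}(Nt))_{i\in\mathbb Z}$. Every limit point $\mu$ of these averages satisfies*
$$
\bar s(\mu)\ge\frac1{|I|}\int_Is_0\,dx.
$$

*(ii) If $\lambda$ is a shock-free solution on $[0,T]$, then*
$$
H(f_{Nt}\,|\,\nu_t^N)=o(N)\qquad\text{for every }t\in[0,T].
$$
*In particular, for continuous $\phi$, the sums $N^{-1}\sum_j\phi(j/N)(r_j,p_j,e_j)(Nt)$ converge in probability to $\int\phi\,(\ell,u,E)(t,x)\,dx$.*

**Remark 1.2.** Up to an additive constant, every polynomial of even degree $n\geq2$ with positive leading coefficient satisfies (1.3), with $q=n/(n-1)$. Convexity is not needed. Nonnegative superlinear potentials with bounded $V''$ satisfy (1.3) with $q=2$.

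**Remark 1.3.** Shock-free solutions include all Lipschitz solutions of (1.2), and all piecewise $C^1$ solutions whose jumps are contact discontinuities. They also include the stationary states with constant $u,\tau$ and any measurable temperature bounded away from $0$ and $\infty$. Part (i) does not involve a solution of (1.2), and remains valid after shocks have formed.

**Remark 1.4.** The exchange rate may be fixed, as in [BO], or may tend to zero. The white noise raises the mean energy per site by only $\delta Nt$. It is used in one place, estimate (2.8), as a limit of resolution. The strictly conservative case $\delta=0$ is **not** covered here, nor is the three-dimensional gas of [OVY].

**Remark 1.5.** Lemma 2.5 is essentially the ergodic theorem of Fritz, Funaki and Lebowitz [FFL]; we include a proof under (1.3). The Gronwall argument for a measure-valued limit follows [BDS, DST]. Entropies of finite-volume marginals go back to Holley [H], and graded spatial weights are familiar from propagation estimates such as [LLL]. The new part is the flux estimate in Lemmas 2.1–2.4.

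## 2. Proof of Theorem 1.1

We first define a cut-off entropy functional and show that it almost increases. We then identify the local limits of the chain, and conclude with (1.4).

Fix $T>0$. Constants $C$ do not depend on $N$, which is taken large. We put $q'=q/(q-1)$ and write $\|\cdot\|_a$ for the $L^a$ norm of a random variable.

We use the following standard facts. The entropy $S$ is concave and subadditive, and does not decrease when independent noise is added. It is upper semicontinuous along weakly convergent, uniformly integrable sequences. For a real variable $Y$, $S(Y)\le C+\log(1+\mathbb E|Y|)$. For $\lambda\in\mathcal K$ and $|h|\le C(1+e)$, the entropy inequality gives
$$
|\mu(h)-\nu_\lambda(h)|\le C\big(H+\sqrt H\big),\qquad H=H(\mu|\nu_\lambda). \tag{2.1}
$$

Relative entropy with respect to a product measure is superadditive. So (2.1) and the hypothesis on $f_0$ give, for $h=r,p,e$ and uniformly in $J\subset\mathbb Z_N$,
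$$
\sum_j\big|\mathbb Eh(\omega_j(0))-\nu_{\lambda_j(0)}(h)\big|=o(N),\qquad S(\omega_J(0))=\sum_{j\in J}s(\lambda_j(0))+o(N). \tag{2.2}
$$
Since $\mathcal L\sum_je_j=\delta N$, the process does not explode. Uniformly for $t\le NT$,
$$
\frac1N\sum_j\mathbb Ee_j(t)\longrightarrow\int E(\lambda(0,x))\,dx. \tag{2.3}
$$
Define $w_j(t)\ge1$ by $w_j^q=1+\mathbb E[e_{j-1}+e_j+e_{j+1}]$. Then $\sum_jw_j^q\le CN$.

### The cut-off entropy functional

A *cut-off* is a set of sites $\Lambda$ with numbers $\sigma_j\in(0,1]$, of one of two kinds:

- $\Lambda=\mathbb Z_N$, and $\sigma_j$ is constant;
- $\Lambda=\{a,\dots,b\}$ is an interval of at most $N-2$ sites, with $\sigma_a=\sigma_b=1$ and $\frac12\le\sigma_{j+1}/\sigma_j\le2$.

Take standard Gaussians $\xi_j,\zeta_j$, independent of each other and of the process. The observed vector $Z=Z(t)$ consists of
$$
\tilde r_j=r_j+\sigma_j\xi_j,\qquad\tilde p_j=p_j+\sigma_j\zeta_j\qquad(j\in\Lambda),
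$$
except that $\tilde r_a$ is omitted when $\Lambda$ is an interval. Its density $g$ is smooth and positive. Our functional is $S(Z(t))$.

Put $X_i=\mathbb E[\zeta_i|Z]$ and $Y_i=\mathbb E[\xi_i|Z]$. Differentiating the Gaussian kernel gives
$$
\partial_{\tilde p_i}\log g(Z)=-X_i/\sigma_i,\qquad\partial_{\tilde r_i}\log g(Z)=-Y_i/\sigma_i.
$$
Let $\mathcal I_i=\|X_i\|_2^2/\sigma_i^2$. Let $Z^j$ be the observation of $\omega^j$ with the same $\xi,\zeta$, and let $D_j=\log g(Z^j)-\log g(Z)$.

With $R_j=V'(r_j)-V'(\tilde r_j)$, define
$$
W_i^-=\xi_i+\frac{R_i}{\sigma_i},\qquad W_i^+=\frac{\sigma_i}{\sigma_{i+1}}\xi_{i+1}+\frac{R_{i+1}}{\sigma_i}.
$$
At the ends of an interval, set instead $W_a^-=F_a$ and $W_b^+=F_{b+1}$. All these variables are functions of $(r,\xi)$ alone.

By (1.3), $1+V(r+y)\le e^{C|y|}(1+V(r))$. Hence $|R_j|\le C\sigma_j|\xi_j|e^{C|\xi_j|}(1+V(r_j))^{1/q}$. Therefore
$$
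\|W_i^\pm\|_q\le Cw_i,\qquad\text{and}\qquad W_{i}^+=W_{i+1}^-\ \text{ if }\sigma_i=\sigma_{i+1}. \tag{2.4}
$$

**Lemma 2.1.** *Let $\Phi_i=\mathbb E[X_i(W_i^+-W_i^-)]$. Then*
$$
S(Z(t))-S(Z(0))\ge\int_0^t\Big\{\sum_{i\in\Lambda}(\delta\mathcal I_i+\Phi_i)-\gamma\sum_j\mathbb ED_j\Big\}dt', \tag{2.5}
$$
*and the positive part of $D_j$ satisfies*
$$
\|D_j^+\|_2\le C\big(|\log\min_i\sigma_i|+w_j^{q/2}\big). \tag{2.6}
$$

*Proof.* The vectors $Z=(Z',z)$ and $Z^j=(Z',z^j)$ differ in at most two momenta. Let $\varphi(\cdot|Z')$ be the conditional density of $z$ given $Z'$. It is a Gaussian convolution, so $0<\varphi\le(\min\sigma_i)^{-2}$. Moreover
$$
\mathbb E\big[e^{-|z|}/\varphi(z|Z')\big]=\int e^{-|z|}dz\le C,
$$
so the positive part of $-\log\varphi(z|Z')-|z|$ is bounded in $L^2$. Since $D_j=\log\varphi(z^j|Z')-\log\varphi(z|Z')$, we obtain (2.6).

The density $g$ is the expectation of a Gaussian kernel evaluated at $\omega(t)$. By Dynkin's formula and (2.3), it is absolutely continuous in $t$ with values in $L^1$. For $\eta_\varepsilon(y)=\int_0^y\log(y'+\varepsilon)\,dy'$, we therefore have
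$$
\frac d{dt}\int\eta_\varepsilon(g)=\mathbb E\big[\mathcal L\log(g(Z)+\varepsilon)\big],
$$
where $\mathcal L$ acts on $\omega$ with $g,\xi,\zeta$ frozen.

Integrate in time and let $\varepsilon\downarrow0$. Monotone convergence handles the left side, and also the diffusion terms $-\delta\int|\partial_{\tilde p_i}g|^2/(g+\varepsilon)$. The exchange terms are at most $D_j^+$ and tend to $D_j$, so Fatou's lemma applies. The terms from $\mathcal A$ are dominated, because $X_i,Y_i$ have all moments and $p_i,F_i\in L^q$. This gives (2.5) with $\sum_i\Phi_i$ replaced by
$$
\sum_{j:\ \tilde r_j\text{ observed}}\sigma_j^{-1}\mathbb E[(p_j-p_{j-1})Y_j]+\sum_{i\in\Lambda}\sigma_i^{-1}\mathbb E[(F_{i+1}-F_i)X_i]. \tag{2.7}
$$

For observed coordinates, independence gives
$$
\mathbb E[\tilde p_iY_j]=\mathbb E[\tilde p_i\xi_j]=0,\qquad \mathbb E[V'(\tilde r_j)X_i]=\mathbb E[V'(\tilde r_j)\zeta_i]=0.
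$$
Consequently $\mathbb E[p_iY_j]=-\sigma_i\mathbb E[\zeta_iY_j]=-\sigma_i\mathbb E[X_i\xi_j]$, and $\mathbb E[F_jX_i]=\mathbb E[R_jX_i]$. Substituting these into (2.7) gives $\sum_i\Phi_i$. ∎

Where the blur is very fine, the white noise absorbs $\Phi_i$. All moments of $X_i$ are bounded, so Cauchy–Schwarz gives $\|X_i\|_{q'}^{q'}\le C\|X_i\|_2=C\sigma_i\sqrt{\mathcal I_i}$. Apply Hölder's inequality, (2.4) and Young's inequality. The exponent conjugate to $2q'$ is at most $q$, so for $\sigma_i^2\le\delta$,
$$
|\Phi_i|\le Cw_i(\sigma_i^2\mathcal I_i)^{1/(2q')}\le\delta\mathcal I_i+Cw_i^q(\sigma_i^2/\delta)^{1/(2q')}. \tag{2.8}
$$

Next we measure the effect of an exchange. Let $f_t^j(\omega)=f_t(\omega^j)$ and $d_j(t)=\|\sqrt{f_t}-\sqrt{f_t^j}\|_{L^2(d\omega)}$. Write $\langle\cdot\rangle$ for the average over $j\in\mathbb Z_N$ and $t\in[0,NT]$.

**Lemma 2.2.** *The law $f_t$ has a density, $S(f_t)\ge S(f_0)$, and $\langle d^2\rangle\le C/(\gamma N)$.*

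*Proof.* Suppose that $\tilde p_{j-1}$ and $\tilde p_j$ are observed and $\sigma_{j-1}=\sigma_j$. Then $Z^j$ has the density $g^j$ obtained from $g$ by exchanging these two arguments. Hence
$$
-\mathbb ED_j=\tfrac12\int(g-g^j)\log(g/g^j)\ge2\big\|\sqrt g-\sqrt{g^j}\big\|_{L^2}^2\ge0. \tag{2.9}
$$
Use (2.5), (2.8) and (2.9) with $\Lambda=\mathbb Z_N$, and let $\sigma\to0$ at fixed $N$. We have $S(Z(0))\ge S(f_0)$, and $\limsup S(Z(t))\le S(f_t)$ by upper semicontinuity. Thus $S(f_t)\geq S(f_0)>-\infty$, so $f_t$ has a density. Fatou's lemma then gives
$$
S(f_t)\ge S(f_0)+2\gamma\int_0^t\sum_jd_j^2\,dt'.
$$
Finally, $S(f_{NT})-S(f_0)\le CN$ by (2.2) and (2.3). ∎

### The entropy flux

The next lemma uses the fact that an exchange reverses the Hamiltonian motion along one bond. Its constant does not depend on the size of the blur.

**Lemma 2.3.** *Suppose that $\tilde p_{j-1}$ and $\tilde p_j$ are observed and $\sigma_{j-1}=\sigma_j$. For every function $W$ of $(r,\xi)$,*
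$$
|\mathbb E[(X_{j-1}-X_j)W]|\le C\|W\|_q\,d_j^\kappa.
$$

*Proof.* Normalize $\|W\|_q=1$. Let $\chi=\zeta_{j-1}-\zeta_j$, $\chi_M=\chi\mathbf 1_{|\chi|\le M}$ and $W_M=W\mathbf 1_{|W|\le M}$. For a law $P$ of $(\omega,\xi,\zeta)$, set
$$
\mathcal B(P)=\mathbb E_P\big[\mathbb E_P[\chi_M|Z]\,\mathbb E_P[W_M|Z]\big].
$$
Let $P$ now be the actual law. Put $q_1=(1+q)/2$ and $\beta=(q-1)/(q+1)$. By Hölder's and Jensen's inequalities,
$$
|\mathbb E[(X_{j-1}-X_j)W]-\mathcal B(P)|\le\|\chi\|_{q_1'}\|W-W_M\|_{q_1}+\|\chi-\chi_M\|_{q'}\le CM^{-\beta}.
$$

Let $P'$ be the image of $P$ under the exchange of $(p_{j-1},\zeta_{j-1})$ with $(p_j,\zeta_j)$. This map permutes the coordinates of $Z$, changes the sign of $\chi_M$, and fixes $W_M$. Hence $\mathcal B(P')=-\mathcal B(P)$. Also $\|P-P'\|_{L^1}=\|f_t-f_t^j\|_{L^1}\le2d_j$.

We can write $\mathcal B(P)=\int a_1a_2/g\,dz$, where $a_1=g\,\mathbb E[\chi_M|Z=z]$ and $a_2=g\,\mathbb E[W_M|Z=z]$. The functions $a_1,a_2,g$ are linear in $P$, with $L^1$ operator norms at most $M,M,1$. On the convex cone $|a_1|,|a_2|\le Mg$, the partial derivatives of $a_1a_2/g$ are bounded by $M,M,M^2$. Therefore
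$$
2|\mathcal B(P)|=|\mathcal B(P)-\mathcal B(P')|\le3M^2\|P-P'\|_{L^1}\le 6M^2d_j.
$$
Take $M=d_j^{-1/(2+\beta)}$, or let $M\to\infty$ if $d_j=0$. Since $\beta/(2+\beta)=\kappa$, the lemma follows. ∎

Let $L$ be the least integer with $4^{-L}\le\delta N^{-4q'}$. Then $L\le CN^c$. Put
$$
\sigma_*=2^{-L},\qquad m=\lceil N^{4c}\rceil,\qquad\hat\omega_j=\omega_j+\sigma_*(\xi_j,\zeta_j).
$$

**Lemma 2.4.** *For every arc $I$ with $0<|I|<1$, uniformly in $t\le NT$,*
$$
S(\hat\omega_{I_N}(t))\ge N\int_Is_0\,dx-o(N).
$$

*Proof.* Let $n=\lceil N^{1-c/2}\rceil$. Take a *core* interval of $|I_N|+n$ sites, on which $\sigma_j=\sigma_*$. On each side attach $L$ consecutive blocks of $m$ sites, with $\sigma_j=2^l\sigma_*$ on the $l$-th block. This is a cut-off. We estimate the terms of (2.5), leaving the position of the core free for now.

*The core.* By (2.8) and the choice of $L$,
$$
\sum_{i\in\text{core}}(\delta\mathcal I_i+\Phi_i)\ge-CN^{-2}\sum_iw_i^q\ge-C/N.
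$$

*The blocks.* For a block $B=\{i_0,\dots,i_1\}$, summation by parts and (2.4) give
$$
\sum_{i\in B}\Phi_i=\mathbb E[X_{i_1}W_{i_1}^+]-\mathbb E[X_{i_0}W_{i_0}^-]+\sum_{j=i_0+1}^{i_1}\mathbb E[(X_{j-1}-X_j)W_j^-].
$$
Lemma 2.3 bounds the last sum.

In the two end terms, replace $X_{i_0}$ and $X_{i_1}$ by $\bar X=m^{-1}\sum_{i\in B}X_i$. Each difference $X_{i_1}-X_i$ or $X_{i_0}-X_i$ telescopes, so Lemma 2.3 bounds the error. Since $\bar X$ is the conditional expectation of an average of $m$ independent Gaussians, $\|\bar X\|_{q'}\le Cm^{-1/2}$. Thus
$$
\Big|\sum_{i\in B}\Phi_i\Big|\le C(w_{i_0}+w_{i_1})\Big(m^{-1/2}+\sum_{j\in B}d_j^\kappa\Big)+C\sum_{j\in B}w_jd_j^\kappa. \tag{2.10}
$$

*The exchanges.* If neither exchanged momentum is observed, then $D_j=0$. If both are observed with equal blur, (2.9) gives the favourable sign. There remain $2L+2$ bonds, at the interfaces and at the two ends.

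For fixed $\xi,\zeta$, the function $D_j$ is odd under $\omega\mapsto\omega^j$. Averaging over $\xi,\zeta$ is understood in the following integrals. By Cauchy–Schwarz and (2.6),
$$
\mathbb ED_j=\int(f_t-f_t^j)D_j^+\le\|D_j^+\|_2\Big(\int_{f_t>f_t^j}\frac{(f_t-f_t^j)^2}{f_t}\Big)^{1/2}\le C(L+w_j^{q/2})\,d_j. \tag{2.11}
$$

*The choice of position.* Let $\mathcal R\ge0$ be the sum of $C/N$, the bounds (2.10) over the $2L$ blocks, and $\gamma$ times the bounds (2.11) over the remaining bonds. Then $S(Z(t))\ge S(Z(0))-\int_0^{NT}\mathcal R\,dt'$.

Average $\mathcal R$ over time and over the $N$ positions of the core. We use Hölder's inequality, $\langle w^q\rangle\le C$, Lemma 2.2 and $\kappa q'\le2$. The average is at most
$$
C\Big(N^{-1}+Lm^{-1/2}+Lm(\gamma N)^{-\kappa/2}+L^2(\gamma/N)^{1/2}\Big)\le CN^{-c},
$$
because $\gamma N\ge N^\alpha$, $\gamma/N\le N^{-\alpha}$ and $\alpha\kappa=12c$.

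There are $n+1$ positions at which the core contains $I_N$. At one of them,
$$
\int_0^{NT}\mathcal R\,dt'\le CN^{2-c}/n=o(N).
$$
Fix that position. The vector $Z$ consists of $\hat\omega_{I_N}$ and $O(N^{1-c/2})$ further coordinates, each of entropy at most $C\log N$. Hence $S(Z(t))\le S(\hat\omega_{I_N}(t))+o(N)$. On the other hand, by (2.2),
$$
S(Z(0))\ge S(\omega_\Lambda(0))-S(r_a(0))\geq N\int_Is_0\,dx-o(N).
$$
Combining these inequalities proves the lemma. ∎

*Proof of part (i).* Fix $k$. Partition $I_N$ into blocks of $k$ consecutive sites, with fewer than $2k$ sites left over, and average over the $k$ possible offsets. Subadditivity and concavity give
$$
S(\hat\omega_{I_N})\le\frac{|I_N|-k+1}{k}\,S(\hat\mu_k^N)+Ck\log N.
$$
Here $\hat\mu_k^N$ is the average of the laws of $\hat\omega$ on the $k$-site blocks in $I_N$.

Since $\sigma_*\to0$, the laws $\hat\mu_k^N$ converge, along the subsequence defining $\mu$, to the $k$-site marginal of $\mu$. By (1.3) and (2.3), $|r|+|p|$ is uniformly integrable. Lemma 2.4 and upper semicontinuity now prove (i). By concavity, the same proof applies if we also average over an interval of times. ∎

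### Local limits

From now on $t$ denotes macroscopic time. Choose $t\in[0,T]$ and $j\in\mathbb Z_N$ uniformly, and consider the law of $\big(t,j/N,(\omega_{j+i}(Nt))_{i\in\mathbb Z}\big)$. By (1.3) and (2.3), these laws are tight, and $r_0,p_0,F_0$ are uniformly integrable. Along a subsequence they converge to $T^{-1}dt\,dx\,\mu_{t,x}(d\omega)$.

For almost every $(t,x)$, the law $\mu=\mu_{t,x}$ has the following properties:

(a) it is translation invariant, and $\mu(e_0)<\infty$;

(b) it is invariant under the exchanges;

(c) $\mu(\mathcal AG)=0$ for every local $G\in C_b^1$;

(d) $\bar s(\mu)\ge s_0(x)$.

Property (a) follows from the averaging in $j$ and Fatou's lemma. Property (b) follows from $\langle d\rangle\to0$.

For (c), apply Dynkin's formula to $N^{-1}\sum_j\phi(t,j/N)G_j$. Here $G_j$ are the translates of a smooth, compactly supported local function, and $\phi$ is smooth and vanishes at $t=0,T$. Divide by the time factor $N$. The time derivative contributes $O(1/N)$ and the white noise $O(\delta)$. The exchanges contribute $O(\gamma\langle d\rangle)=O(\sqrt{\gamma/N})$. Thus the term with $\mathcal A$ vanishes in the limit. Take a countable dense family of $G$, and extend by truncation and mollification.

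For (d), we use the integral representation of the entropy per site: if $\mu=\int\mu_y\,P(dy)$ with all $\mu_y$ translation invariant, then
$$
\bar s(\mu)=\int\bar s(\mu_y)\,P(dy). \tag{2.12}
$$
This is [G, Theorem 15.20], applied with the reference measure $e^{-|r|-|p|}dr\,dp$. It holds here because $\mu(|r_0|+|p_0|)<\infty$. By the time-averaged form of (i) and (2.12), the average of $\bar s(\mu_{t,x})-s_0(x)$ over every small rectangle is nonnegative. Lebesgue differentiation gives (d).

**Lemma 2.5.** *If $\mu$ satisfies (a)–(c) and $\bar s(\mu)>-\infty$, then $\mu=\int\nu_{\lambda'}^{\otimes\mathbb Z}\,\Pi(d\lambda')$ for some probability $\Pi$ on $\mathbb R^2\times(0,\infty)$.*

*Proof.* By de Finetti's theorem, there is a shift-invariant random probability $\pi$ on $\mathbb R$ such that, given $r$ and $\pi$, the $p_j$ are independent with law $\pi$. The variance $\theta$ of $\pi$ is almost surely finite. It is positive, because finite entropy implies $p_0\ne p_1$ almost surely.

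For $h\in C_b^1(\mathbb R)$, let $h_n=n^{-1}\sum_{j=1}^nh(p_j)$, which tends to $\pi(h)$. Then
$$
\mathcal Ah_n=\frac{\pi(h')}n(F_{n+1}-F_1)+\frac1n\sum_{j=1}^n\big(h'(p_j)-\pi(h')\big)(F_{j+1}-F_j).
$$
Given $(r,\pi)$, the last term has $L^2$ norm at most $Cn^{-1}(\sum_{j=1}^{n+1}|F_j|^q)^{1/q}$. So $\mathcal Ah_n\to0$ in $L^1(\mu)$. Applying (c) to $G$ times finite products of such $h_n$ shows that $\mu(\mathcal AG|\pi)=0$. After conditioning, we may therefore assume that $\pi$ is deterministic.

Take $G=\phi(r)h(p_j)$ in (c), with $\phi$ local and in $C_b^1$. This gives
$$
\operatorname{Cov}_\pi(p,h)\,\mu(\partial_{r_j}\phi-\partial_{r_{j+1}}\phi)=\pi(h')\,\mu\big(\phi\,(F_j-F_{j+1})\big). \tag{2.13}
$$
Letting $h$ approximate the identity, we see that $\mu(\theta\partial_{r_j}\phi-F_j\phi)$ does not depend on $j$. Take Cesàro means as $j\to\infty$, and let $\tau$ be the ergodic average of the $F_j$. We obtain, for every $j$,
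$$
\mu\big(\theta\,\partial_{r_j}\phi-(F_j-\tau)\phi\big)=0.
$$

The variable $\tau$ is a function of $(r_i)_{i\ne j}$. The last identity therefore says that the conditional law of $r_j$, given these variables, has density proportional to $e^{-(V(r)-\tau r)/\theta}$. Hence, given $\tau$, the $r_j$ are independent with that density.

Finally, take $\phi=\arctan r_j$ in (2.13). It gives $\operatorname{Cov}_\pi(p,h)=\theta\,\pi(h')$ for all $h$, which characterizes the Gaussian law. ∎

### The weighted estimate

**Lemma 2.6.** *Let $\lambda\in\mathcal K$, and let $\mu$ be a mixture as in Lemma 2.5, with $\mu(e_0)<\infty$ and $\bar s(\mu)\ge s(\lambda)$. Put $\mathcal G=(\mu-\nu_\lambda)(e_0-up_0-\tau r_0)$. Then $\mathcal G\ge0$ and*
$$
\big|\mu(F_0)-\tau-\mathcal T_\ell(\ell,s)\,(\mu(r_0)-\ell)\big|\le C\mathcal G.
$$

*Proof.* Let primes denote the quantities attached to $\lambda'$, and write $H'=H(\nu_{\lambda'}|\nu_\lambda)$. We claim that
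$$
|\tau'-\tau-\mathcal T_\ell\,(\ell'-\ell)-\mathcal T_s\,(s'-s)|\le CH', \tag{2.14}
$$
with the derivatives of $\mathcal T$ taken at $(\ell,s)$.

For $\lambda'$ in a fixed small neighbourhood of $\lambda$, this is Taylor's formula, since $H'$ is then comparable to $|\lambda'-\lambda|^2$. Outside that neighbourhood $H'$ is bounded below, because it increases along rays from $\lambda$ in the natural parameters $(u,\tau,-1)/\theta$. There, (2.1) and (1.4) bound each of $|\tau'-\tau|$, $|\ell'-\ell|$ and $|s'-s|$ by $CH'$. This proves (2.14).

By (1.4) and (2.12),
$$
\mathcal G=\theta\int H'\,d\Pi+\theta\big(\bar s(\mu)-s\big),
$$
and both terms are nonnegative. Integrating (2.14) against $\Pi$ proves the lemma. ∎

*Proof of part (ii).* Let $\lambda$ be a shock-free solution, and define
$$
A_N(t)=\frac1N\sum_j\mathbb E\big[e_j-u(t,\tfrac jN)p_j-\tau(t,\tfrac jN)r_j\big](Nt),\qquad A(t)=\int(E-u^2-\tau\ell)\,dx.
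$$
The energy has a constant coefficient in $A_N$, so (2.3) controls it and no energy current appears.

Apply Dynkin's formula to the other two terms, first with smooth functions in place of $u,\tau$. After summation by parts, the exchanges contribute $O(\gamma/N)$. Pass to the limit along the subsequence chosen above. Then let the smooth functions tend to $u,\tau$ uniformly, with bounded derivatives converging almost everywhere. Since $A_N(0)\to A(0)$ by (2.2), we get, for every $t$,
$$
\lim A_N(t)=A(0)+\int_0^t\!\!\int\big[(\tau_x-u_t)\,\mu_{t',x}(p_0)+u_x\,\mu_{t',x}(F_0)-\tau_t\,\mu_{t',x}(r_0)\big]dx\,dt'.
$$
The Euler equations give $u_t=\tau_x$, $\tau_t=\mathcal T_\ell u_x$ and $A'=\int(u_x\tau-\tau_t\ell)\,dx$. Hence $\mathcal E(t)=\lim A_N(t)-A(t)$ satisfies
$$
\mathcal E(t)=\int_0^t\!\!\int u_x\big[\mu_{t',x}(F_0)-\tau-\mathcal T_\ell\,(\mu_{t',x}(r_0)-\ell)\big]dx\,dt'.
$$

By (d) and Lemma 2.5, Lemma 2.6 applies to $\mu_{t,x}$ and $\lambda(t,x)$ for almost every $(t,x)$. Fatou's lemma for the energy, tested against nonnegative functions of time, gives $0\le\int\mathcal G\,dx\le\mathcal E(t)$ for almost every $t$. Thus
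$$
0\le\mathcal E(t)\le C\|u_x\|_\infty\int_0^t\mathcal E(t')\,dt',
$$
and $\mathcal E\equiv0$ by Gronwall's lemma. The subsequence was arbitrary, so
$$
A_N(t)\to A(t)\qquad\text{for every }t\in[0,T]. \tag{2.15}
$$

It remains to recover the relative entropy. Fix $t$ and $\varepsilon>0$. Choose $\vartheta$, constant on each of finitely many proper arcs, with values in the temperature range of $\mathcal K$ and $\|\vartheta-\theta(t,\cdot)\|_{L^1}\le\varepsilon$. Let $\lambda_j^\varepsilon=(u,\tau,\vartheta)(t,j/N)$, and let $\hat f_j$ be the law of $\hat\omega_j(Nt)$.

Subadditivity and Lemma 2.4, applied on each arc, give
$$
\frac1N\sum_j\vartheta(j/N)\,S(\hat f_j)\ge\int\vartheta\,s_0\,dx-o(1).
$$
By (1.3), the blur changes the means of $r_j,p_j,e_j$ by at most $C\sigma_*(1+\mathbb Ee_j)$. So (1.4) and (2.15) yield
$$
\limsup_{N\to\infty}\frac1N\sum_j\vartheta(j/N)\,H(\hat f_j|\nu_{\lambda_j^\varepsilon})\le C\varepsilon.
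$$
Apply (2.1) and let $\varepsilon\to0$. For $h=r,p,e$,
$$
\sum_j\big|\mathbb Eh(\omega_j(Nt))-\nu_{\lambda_j(t)}(h)\big|=o(N).
$$

Now $-\log\nu_{\lambda_j(t)}$ is affine in $(r,p,e)$ with bounded coefficients. Lemma 2.2 and (2.2) therefore give
$$
H(f_{Nt}|\nu_t^N)=\sum_js(\lambda_j(t))-S(f_{Nt})+o(N)\le N\int s_0\,dx-S(f_0)+o(N)=o(N).
$$
The convergence in probability follows from the entropy inequality, since deviations of the empirical fields have exponentially small probability under $\nu_t^N$. This completes the proof of Theorem 1.1. ∎

## References

[BHO] C. Bernardin, F. Huveneers, S. Olla, Hydrodynamic limit for a disordered harmonic chain, Comm. Math. Phys. 365 (2019).

[BO] N. Braxmeier-Even, S. Olla, Hydrodynamic limit for a Hamiltonian system with boundary conditions and conservative noise, Arch. Ration. Mech. Anal. 213 (2014).

[BDS] Y. Brenier, C. De Lellis, L. Székelyhidi Jr., Weak-strong uniqueness for measure-valued solutions, Comm. Math. Phys. 305 (2011).

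[D] C. M. Dafermos, The second law of thermodynamics and stability, Arch. Ration. Mech. Anal. 70 (1979).

[DST] S. Demoulini, D. Stuart, A. Tzavaras, Weak-strong uniqueness of dissipative measure-valued solutions for polyconvex elastodynamics, Arch. Ration. Mech. Anal. 205 (2012).

[FLV] C. Faile, I. Lacroix-Violet, A. Vasseur, Uniqueness and stability of entropy waves among vanishing dissipation limits from the Navier–Stokes–Fourier system, arXiv:2610.14383.

[FN] E. Feireisl, A. Novotný, Weak-strong uniqueness property for the full Navier–Stokes–Fourier system, Arch. Ration. Mech. Anal. 204 (2012).

[F] J. Fritz, Microscopic theory of isothermal elastodynamics, Arch. Ration. Mech. Anal. 201 (2011).

[FFL] J. Fritz, T. Funaki, J. L. Lebowitz, Stationary states of random Hamiltonian systems, Probab. Theory Related Fields 99 (1994).

[G] H.-O. Georgii, Gibbs Measures and Phase Transitions, de Gruyter, 1988.

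[H] R. Holley, Free energy in a Markovian model of a lattice spin system, Comm. Math. Phys. 23 (1971).

[KVW] M.-J. Kang, A. Vasseur, Y. Wang, Uniqueness of a planar contact discontinuity for 3D compressible Euler system in a class of zero dissipation limits from Navier–Stokes–Fourier system, arXiv:2002.06412.

[KO] T. Komorowski, S. Olla, Ballistic and superdiffusive scales in the macroscopic evolution of a chain of oscillators, Nonlinearity 29 (2016).

[LLL] O. E. Lanford, J. L. Lebowitz, E. H. Lieb, Time evolution of infinite anharmonic systems, J. Stat. Phys. 16 (1977).

[MO] S. Marchesani, S. Olla, Hydrodynamic limit for an anharmonic chain under boundary tension, Nonlinearity 31 (2018).

[OVY] S. Olla, S. R. S. Varadhan, H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, Comm. Math. Phys. 155 (1993).

[SV] D. Serre, A. Vasseur, About the relative entropy method for hyperbolic systems of conservation laws, Contemp. Math. 658 (2016).

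[VW] A. Vasseur, Y. Wang, The inviscid limit to a contact discontinuity for the compressible Navier–Stokes–Fourier system using the relative entropy method, SIAM J. Math. Anal. 47 (2015).

[Y] H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg–Landau models, Lett. Math. Phys. 22 (1991).
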